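# Distinct distances in arbitrary normed spaces: the exponent is 1/d

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that among any $n$ points in any $d$-dimensional normed space, some point determines at least $16^{-d}(n^{1/d}-1)$ distinct distances. The exponent $1/d$ is best possible, so this determines the order of growth in Erdős's distinct distances problem for arbitrary norms, in every dimension. In particular, a $k$-distance set has at most $(16^dk+1)^d$ points. This proves Swanepoel's 1999 conjectured bound $(k+1)^d$ up to a factor depending only on $d$. The best previous bound for large $k$ was $k^{O(d3^d)}$. We also treat non-symmetric convex distance functions, approximate distances, subsets with no repeated distance, and the measure and packing dimension of distance sets.

## 1. Introduction

How few distinct distances can $n$ points determine in a $d$-dimensional normed space? The answer depends on the norm. For the Euclidean norm, Guth and Katz [4] proved the lower bound $\Omega(n/\log n)$ in the plane, and the recent preprint [7] gives $\Omega_d(n^{2/d})$ for $d\ge3$. For a typical norm in the sense of Baire category, the answer is $(1-o(1))n$, by Alon, Bucić and Sauermann [1].

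We ask what holds for *every* norm. Let $D_d(n)$ be the least number of distinct nonzero distances among $n$ points of $\mathbb R^d$, minimised over all point sets and all norms. A *$k$-distance set* is a set with at most $k$ distinct nonzero distances. The grid $\{0,\dots,k\}^d$ is a $k$-distance set in $\ell_\infty^d$, so $D_d(n)\le\lceil n^{1/d}\rceil-1$.

### Previous results

Swanepoel [11] conjectured that a $k$-distance set in a $d$-dimensional normed space has at most $(k+1)^d$ points. The case $k=1$ is a theorem of Petty [8]. Swanepoel proved the conjecture for $d=2$, and for norms whose unit ball is a parallelotope. He also proved the general bound $2^{kd}$.

For general norms, the known bounds that are polynomial in $k$ have degree exponential in $d$:

| Bound for a $k$-distance set | Source |
|---|---|
| $(k+1)^{(11^d-9^d)/2}$ | Swanepoel [11] |
| $(k+1)^{5^{d+o(d)}}$ | see the survey [12] |
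| $k^{O(d3^d)}$ for $k\ge2$ | Polyanskii [9], building on [5]; another proof is in [6] |

The last of these gives $D_d(n)\ge n^{\Omega(1/(d3^d))}$ for large $n$.

### New results

Throughout, $d\ge1$, $\|\cdot\|$ is an arbitrary norm on $\mathbb R^d$, and $B$ is its unit ball.

**Theorem 1.** *Let $k\ge1$, and let $S\subset\mathbb R^d$ be a finite set in which every point has at most $k$ distinct distances to the other points. Then*
$$|S|\le(16^dk+1)^d .$$
*Consequently, every set of $n\ge2$ points contains a point with at least $16^{-d}(n^{1/d}-1)$ distinct distances to the others, and*
$$16^{-d}\,(n^{1/d}-1)\ \le\ D_d(n)\ \le\ \lceil n^{1/d}\rceil-1 .$$

Thus $D_d(n)=\Theta_d(n^{1/d})$, which is new for every $d\ge3$. We do not prove the exact bound $(k+1)^d$. That would require removing the factor $16^d$, and it remains open.

Theorem 1 follows from a statement about how many points a sphere can carry. A set is *$\delta$-separated* if any two of its points are at distance at least $\delta$. A *shell of width $w$ about $p$* is a set of the form $\{x: r\le\|x-p\|\le r+w\}$.

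**Theorem 2.** *Let $\delta>0$ and $\kappa\ge1$, and let $S\subset\mathbb R^d$ be finite and $\delta$-separated. Suppose that for every $X\subseteq S$ with $|X|\ge2$ there are a point $p\in X$ and a shell of width $3^{-d-2}\delta$ about $p$ containing at least $(|X|-1)/\kappa$ points of $X\setminus\{p\}$. Then*
$$|S|\le(16^d\kappa+1)^d .$$

Every finite set is $\delta$-separated for some $\delta>0$. So Theorem 2 applies to all finite sets if "shell" is replaced by "sphere".

Section 4 gives further consequences of Theorem 2. In Section 5 we prove a fractal counterpart of Theorem 1. Write $\Delta_p(A)=\{\|x-p\|:x\in A\}$, and let $\dim_P$ denote packing dimension.

**Theorem 3.** *For every norm on $\mathbb R^d$ and every nonempty $A\subseteq\mathbb R^d$,*
$$\sup_{p\in A}\ \dim_P\Delta_p(A)\ \ge\ \frac{\dim_PA}{d}.$$

Altaf, Bushling and Wilson [2] proved the lower bound $(\dim_PA)/d$ for the distance set when the norm is polyhedral or $C^1$, and showed that it can be attained. Theorem 3 removes the hypothesis on the norm.

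### The method

One step of our proof resembles the Besicovitch-type argument behind Solé Pi's theorems on covering and packing with homothets of limited capacity [10, Lemma 5.5 and Claim 6.2]. There, homothets with a common point are compared by the directions of their centres as seen from that point. The number of essentially different directions is bounded in terms of $d$ alone, and convexity controls homothets whose directions are close.

We compare directions in the dual space. The points of a sphere about $p$ are the centres of equal balls whose boundaries pass through $p$. We sort these balls by their *supporting hyperplanes* at $p$. Within one class, convexity forces every difference of two centres, however short, to be nearly parallel to one fixed hyperplane. Passing to a sphere and then to one class therefore removes a dimension, with no smoothness assumption.

Passing repeatedly to a popular sphere is also the approach of [5, 9], where the process may last exponentially many steps. The sorting makes it stop after $d$ steps. To keep the cost of each step down to $16^d$, we sort by a weighted sum of all the supporting functionals found so far.

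## 2. Two elementary facts

The dual space carries the dual norm $\|\cdot\|_*$, and all balls are closed. For each $v\ne0$, fix a *norming functional* $J_v$, that is, a linear functional with
$$\|J_v\|_*=1,\qquad J_v(v)=\|v\|.$$
One exists because $B$ has a supporting hyperplane at $v/\|v\|$. The choice is arbitrary and need not be continuous in $v$.

The first fact is the usual subgradient inequality.

**Lemma 4.** *If $x,y\neq p$, then*
$$J_{y-p}(x-y)\ \le\ \|x-p\|-\|y-p\|\ \le\ J_{x-p}(x-y).$$

*Proof.* We have $J_{x-p}(x-y)=\|x-p\|-J_{x-p}(y-p)\ge\|x-p\|-\|y-p\|$. Exchanging $x$ and $y$ gives the other inequality. ∎

**Lemma 5.** *Let $Y$ be a finite set, and let $G$ map $Y$ into a ball of radius $R$ in a $d$-dimensional normed space. For every $\rho>0$, some ball of radius $\rho$ contains $G(y)$ for at least $\big(\tfrac{\rho}{R+\rho}\big)^d|Y|$ elements $y\in Y$.*

*Proof.* Choose $z$ uniformly at random in the concentric ball of radius $R+\rho$. That ball contains the ball of radius $\rho$ about each $G(y)$. So $z$ is within distance $\rho$ of $G(y)$ with probability $(\rho/(R+\rho))^d$. Now take the expected number of such $y$. ∎

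## 3. Proof of Theorem 2

Put $Q=16^d\kappa$ and $w=3^{-d-2}\delta$. Suppose for a contradiction that $|S|>(Q+1)^d$.

### Step 1: nested sets

We construct sets $S=X_0\supseteq X_1\supseteq\dots\supseteq X_d$ and points $p_j\in X_{j-1}\setminus X_j$ for $1\le j\le d$. For $x\notin\{p_1,\dots,p_j\}$, define the functional
$$F_j(x)=\sum_{l=1}^{j}3^{\,j-l}J_{x-p_l},$$
so that $F_0=0$ and $F_j(x)=3F_{j-1}(x)+J_{x-p_j}$. We require:

- **(a)** if $j\ge1$, then $X_j$ lies in a shell of width $w$ about $p_j$;
- **(b)** $F_j(X_j)$ lies in a ball of radius $1/12$ in the dual space;
- **(c)** $|X_j|>(Q+1)^{d-j}$.

These conditions hold for $j=0$. Let $1\le j\le d$, and suppose that $X_{j-1}$ has been constructed. By (c) it has at least two points. The hypothesis gives a point $p_j\in X_{j-1}$ and a set $Y\subseteq X_{j-1}\setminus\{p_j\}$, lying in a shell of width $w$ about $p_j$, with $|Y|\ge(|X_{j-1}|-1)/\kappa$.

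By (b) for $j-1$, the set $F_j(Y)$ lies in a dual ball of radius $3\cdot\frac1{12}+1=\frac54$. Apply Lemma 5 with $R=5/4$ and $\rho=1/12$, so that $\rho/(R+\rho)=1/16$. We obtain $X_j\subseteq Y$ satisfying (a) and (b), with
$$|X_j|\ \ge\ \frac{|X_{j-1}|-1}{Q}\ >\ \frac{(Q+1)^{d-j+1}-1}{Q}\ \ge\ (Q+1)^{d-j}.$$
This is (c), and the construction is complete.

### Step 2: differences in $X_j$ are nearly annihilated

We claim that for $0\le j\le d$ and distinct $x,y\in X_j$,
$$\sum_{l=1}^{j}3^{\,j-l}\,\big|J_{x-p_l}(x-y)\big|\ <\ \Big(\frac16+\frac{3^{\,j-d-1}}2\Big)\|x-y\|. \tag{1}$$

For $1\le l\le j$, put
$$a_l=J_{x-p_l}(x-y),\qquad b_l=J_{y-p_l}(y-x).$$
Both $x$ and $y$ lie in $X_l$, so by (a) their distances from $p_l$ differ by at most $w$. Lemma 4 gives $a_l\ge-w$ and $b_l\ge-w$. Hence
$$|a_l|\ \le\ a_l+2w\ \le\ a_l+b_l+3w .$$
By (b),
$$\sum_{l=1}^j3^{\,j-l}(a_l+b_l)=\big(F_j(x)-F_j(y)\big)(x-y)\ \le\ \tfrac16\|x-y\|.$$
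Since $\|x-y\|\ge\delta$, we also have
$$3w\sum_{l=1}^j3^{\,j-l}\ <\ 3w\cdot\frac{3^j}{2}\ \le\ \frac{3^{\,j-d-1}}{2}\|x-y\|.$$
The last three displays together prove (1).

### Step 3: too many independent functionals

By (c), $X_d$ contains two distinct points. Call them $x$ and $p_{d+1}$. For each $1\le m\le d+1$, the points $x$ and $p_m$ are then distinct elements of $X_{m-1}$. Define
$$f_m=J_{x-p_m},\qquad v_m=\frac{x-p_m}{\|x-p_m\|}.$$
Then $f_m(v_m)=1$, and $|f_l(v_m)|\le1$ for all $l,m$.

Apply (1) with $j=m-1$ and $y=p_m$, and multiply by $3/\|x-p_m\|$. This gives
$$\sum_{l<m}3^{\,m-l}|f_l(v_m)|\ <\ \frac12+\frac{3^{\,m-d-1}}2 .$$
For the indices $l>m$, the trivial bound gives
$$\sum_{l=m+1}^{d+1}3^{\,m-l}|f_l(v_m)|\ \le\ \sum_{l=m+1}^{d+1}3^{\,m-l}=\frac12-\frac{3^{\,m-d-1}}2 .$$
Adding these, we get
$$\sum_{l\ne m}3^{\,m-l}|f_l(v_m)|<1\qquad(1\le m\le d+1). \tag{2}$$

The dual space has dimension $d$, so there is a relation $\sum_{l=1}^{d+1}c_l3^{-l}f_l=0$ with the $c_l$ not all zero. Choose $m$ with $|c_m|$ maximal, and evaluate the relation at $3^mv_m$. By (2),
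$$|c_m|\ \le\ \sum_{l\ne m}|c_l|\,3^{\,m-l}|f_l(v_m)|\ <\ |c_m|.$$
This contradiction proves Theorem 2. ∎

## 4. Consequences

### 4.1 Proof of Theorem 1, and sharpness

Let $X\subseteq S$ with $|X|\ge2$, and take any $p\in X$. The other points of $X$ lie on at most $k$ spheres about $p$. One of these spheres contains at least $(|X|-1)/k$ of them. Theorem 2 with $\kappa=k$ gives $|S|\le(16^dk+1)^d$.

For an arbitrary set of $n\ge2$ points, apply this bound with $k$ equal to the largest number of distinct nonzero distances from one point. It gives $k\ge16^{-d}(n^{1/d}-1)$. The upper bound on $D_d(n)$ comes from $n$ points of the grid $\{0,\dots,\lceil n^{1/d}\rceil-1\}^d$ in $\ell_\infty^d$. ∎

The exponent is attained whenever the unit ball is a polytope.

**Proposition 6.** *If $B$ is a polytope, then for each $m\ge1$ there is a set of $(m+1)^d$ points with at most $dm$ distinct nonzero distances. Hence, for every polyhedral norm, the least number of distances among $n$ points is $\Theta(n^{1/d})$, with constants depending only on $d$.*

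*Proof.* Use induction on $d$, starting from a single point in dimension $0$. Let $\Phi$ be a facet of $B$, let $v$ be in its relative interior, and let $H$ be the linear hyperplane parallel to $\Phi$.

The norm on $H$ is polyhedral. So $H$ contains a set $S'$ of $(m+1)^{d-1}$ points with at most $(d-1)m$ distances. Shrink $S'$ until $v+S'-S'\subseteq\Phi$, and put
$$S=\{iv+s:\ i\in\{0,\dots,m\},\ s\in S'\}.$$
For $i>j$ and $s,s'\in S'$, convexity gives $(i-j)v+s-s'\in(i-j)\Phi$, so this vector has norm $i-j$. Thus the only new distances are $1,\dots,m$. The matching lower bound is Theorem 1. ∎

### 4.2 Homothets of an arbitrary convex body

Central symmetry is not needed. The following bound is uniform over all convex bodies and all choices of centre.

**Corollary 7.** *Let $C\subset\mathbb R^d$ be a convex body with the origin in its interior, and let $k\ge1$. Let $S$ be a finite set such that, for each $p\in S$, the set $S\setminus\{p\}$ is covered by the boundaries of $k$ homothets $p+\lambda C$ with $\lambda>0$. Then $|S|\le(2\cdot16^dk+1)^d$.*

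*Proof.* Let $\gamma(v)=\min\{\lambda\ge0:v\in\lambda C\}$, and use the norm $\|v\|=\max\{\gamma(v),\gamma(-v)\}$.

Let $X\subseteq S$ have $m\ge2$ points. Every pair of points of $X$ can be ordered as $(p,x)$ so that $\|x-p\|=\gamma(x-p)$. Hence, for some $p\in X$, this equality holds for at least $(m-1)/2$ points $x\in X\setminus\{p\}$. These points lie on at most $k$ spheres of $\|\cdot\|$ about $p$. Apply Theorem 2 with $\kappa=2k$. ∎

### 4.3 Approximate distances and measure

**Corollary 8.** *Let $S$ be finite and $\delta$-separated, and let $k\ge1$. Suppose that, for each $p\in S$, the distances from $p$ to the other points are covered by $k$ intervals of length $\delta$. Then $|S|\le(9\cdot48^dk+1)^d$.*

*Proof.* Divide each interval into $3^{d+2}$ equal parts, and apply Theorem 2 with $\kappa=3^{d+2}k$. ∎

Let $\mathcal L^1$ denote Lebesgue measure on the line.

**Corollary 9.** *Every nonempty compact set $A\subset\mathbb R^d$ contains a point $p$ with*
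$$\mathcal L^1(\Delta_p(A))\ \ge\ \frac1{9\cdot48^d}\Big(\frac{\operatorname{vol}A}{\operatorname{vol}B}\Big)^{1/d}.$$

The example $A=rB$ shows that this is sharp up to the constant.

*Proof.* For $\delta>0$, let $S_\delta$ be a maximal $\delta$-separated subset of $A$. It is finite, and the balls of radius $\delta$ about its points cover $A$.

Choose $p_\delta\in S_\delta$ to maximise the number of intervals $[i\delta,(i+1)\delta]$, $i\in\mathbb Z$, that meet $\Delta_{p_\delta}(A)$. Call this number $k_\delta$. By Corollary 8,
$$\frac{\operatorname{vol}A}{\operatorname{vol}B}\ \le\ \delta^d|S_\delta|\ \le\ \big(9\cdot48^d\,\delta k_\delta+\delta\big)^d. \tag{3}$$

Let $\delta\to0$ along a sequence on which $p_\delta$ converges to some $p\in A$. The $k_\delta$ intervals have disjoint interiors and lie within distance $\delta+\|p_\delta-p\|$ of $\Delta_p(A)$. Since $\Delta_p(A)$ is compact, the measure of this neighbourhood tends to $\mathcal L^1(\Delta_p(A))$. Hence $\limsup\delta k_\delta\le\mathcal L^1(\Delta_p(A))$, and (3) gives the claim. ∎

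### 4.4 Subsets with no repeated distance

Here we combine Theorem 2 with the standard sampling and deletion argument. See [3] for the Euclidean version of the problem.

**Corollary 10.** *Let $S$ be a set of $n\ge2$ points, and let $t$ be the largest size of a subset of $S$ whose pairwise distances are all different. Then $n\le(8\cdot16^dt^3+1)^d$. In particular, $t=\Omega_d(n^{1/(3d)})$.*

The grid in $\ell_\infty^d$ has $t=O(n^{1/(2d)})$. So the best exponent valid for all norms lies between $1/(3d)$ and $1/(2d)$.

*Proof.* Note that $t\ge2$. Let $X\subseteq S$ have $m\ge2$ points. Let $a$ be the largest number of points of $X$ on a sphere of positive radius about a point of $X$. By Theorem 2, it suffices to prove $a\ge(m-1)/(8t^3)$. This is clear if $m-1\le8t^3$, so assume $m-1>8t^3$.

A *coincidence* is an unordered pair of different segments of equal length with endpoints in $X$. There are at most $m(m-1)a/2$ coincidences on three points, and at most $m(m-1)(m-2)a/8$ on four points. In a uniformly random $2t$-element subset of $X$, the expected number of coincidences is therefore at most
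$$\frac{a(2t)^3}{2(m-2)}+\frac{a(2t)^4}{8(m-3)}\ \le\ \frac{4t^4a}{m-3}.$$

On the other hand, every $2t$-element subset has at least $t$ coincidences. Indeed, deleting one point from each coincidence leaves a set with no repeated distance, and such a set has at most $t$ points. Thus
$$a\ \ge\ \frac{m-3}{4t^3}\ \ge\ \frac{m-1}{8t^3}.\qquad∎$$

## 5. Packing dimension

Sorting by supporting functionals also gives a decomposition of arbitrary sets.

**Proposition 11.** *Every set $A\subseteq\mathbb R^d$ with at least two points is a countable union of sets $A'$ with the following property. There are $r\le d$ points $p_1,\dots,p_r\in A$, depending on $A'$, such that*
$$\|x-y\|\ \le\ 4\sum_{i=1}^r\big|\,\|x-p_i\|-\|y-p_i\|\,\big|\qquad\text{for all }x,y\in A'. \tag{4}$$

*Proof.* Fix a countable dense subset $P$ of $A$. For $x\in A$, let
$$G_x=\{J_{x-p}:p\in P\setminus\{x\}\},$$
and let $r$ be the dimension of its linear span. Then $1\le r\le d$.

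As in the construction of an Auerbach basis, fix a determinant on this span. Choose $p_1,\dots,p_r\in P\setminus\{x\}$ so that $|\det(J_{x-p_1},\dots,J_{x-p_r})|$ is at least half of its supremum over all such choices. This supremum is finite and positive. By Cramer's rule, every element of $G_x$ is a linear combination of the $J_{x-p_i}$ with coefficients of absolute value at most $2$.

Let $y\in A\setminus\{x\}$. For every $p\in P\setminus\{x\}$,
$$\|x-p\|-\|y-p\|\ \le\ J_{x-p}(x-y)\ \le\ 2\sum_{i=1}^r|J_{x-p_i}(x-y)|.$$
Letting $p\to y$ gives
$$\|x-y\|\ \le\ 2\sum_{i=1}^r|J_{x-p_i}(x-y)|. \tag{5}$$

Partition the dual unit sphere into finitely many cells of diameter at most $1/(4d)$. Sort the points $x\in A$ by the tuple $(p_1,\dots,p_r)$ chosen for $x$, and by the cells containing $J_{x-p_1},\dots,J_{x-p_r}$. This gives countably many classes.

Suppose that $x$ and $y$ are distinct points of one class. In Lemma 4 with $p=p_i$, the two outer terms differ by at most $\|x-y\|/(4d)$. Therefore
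$$|J_{x-p_i}(x-y)|\ \le\ \big|\,\|x-p_i\|-\|y-p_i\|\,\big|+\frac{\|x-y\|}{4d}.$$
Substitute this into (5). The error terms contribute at most $\frac12\|x-y\|$, and (4) follows. ∎

*Proof of Theorem 3.* We use three standard properties of packing dimension (see [13]):

- it is monotone and countably stable;
- it is invariant under bi-Lipschitz maps;
- $\dim_P(U\times V)\le\dim_PU+\dim_PV$.

We may assume that $A$ has at least two points. Let $s=\sup_{p\in A}\dim_P\Delta_p(A)$, and let $A'$ be one of the sets in Proposition 11. The map $x\mapsto(\|x-p_i\|)_{i\le r}$ is Lipschitz, and by (4) it is a bi-Lipschitz embedding of $A'$ into $\prod_{i\le r}\Delta_{p_i}(A)$. Hence $\dim_PA'\le rs\le ds$. Countable stability gives $\dim_PA\le ds$. ∎
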